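\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}[1]{[\![#1]\!]}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Regularization by fast rotation in a container]
{On the regularization of the Navier--Stokes equations by fast
rotation in a bounded container}
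\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\footnotesize {\bfseries Abstract.} We study the three-dimensional
Navier--Stokes equations in a rotating container with no-slip walls.
If the container is a ball, or any other ellipsoid, we prove that for
arbitrarily large smooth initial data and an arbitrarily large
bounded force the solution is globally regular once the rotation rate
$\Omega$ is large. In an arbitrary bounded Lipschitz container we
prove the same for a fluid which starts in rigid rotation. There,
moreover, all Leray solutions are regular after a time
$O(\Omega^{-1/5})$ and approach one another exponentially. The proofs
rest on a differentiation by parts in time which needs no Fourier
expansion in space.}
\end{quote}

\section{Introduction}\label{S:Intro}

Babin, Mahalov and Nicolaenko \cite{BMN97}, \cite{BMN99} discovered
that fast rotation makes large solutions of the three-dimensional
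Navier--Stokes equations in a periodic box globally regular. A real
rotating fluid, however, is enclosed by walls to which it adheres. In
a frame attached to the container $D\subset\R^3$ its velocity obeys
\begin{equation}\label{NS}
\begin{gathered}
\partial_tu+u\cdot\nabla u+\Omega\,e_3\times u+\nabla p=\Delta u+f,
\qquad \dv u=0,\\
u|_{\partial D}=0,\qquad u(0)=u^0 .
\end{gathered}
\end{equation}
To our knowledge, it was not known for any bounded domain whether a
large $\Omega$ regularizes \eqref{NS}. We show that it does in every
ellipsoid, whatever its shape and its position relative to the axis
(Theorem~\ref{T:ell}). For a container of arbitrary shape we obtain
regularity outside an initial time interval which shrinks to a point
as $\Omega\to\infty$, and which is absent if $u^0=0$
(Theorem~\ref{T:gen}).

The walls defeat the known arguments. Waves cannot escape to
infinity, and there is no convolution structure in which to count
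resonances. Furthermore, the Coriolis and Stokes operators no longer
commute. Rotation creates boundary layers of width $\Omega^{-1/2}$
which last for a time $\Omega^{-1/2}$. The quantity
$\int\|\nabla u\|_{L^2}^4dt$, which usually controls regularity, must
therefore be expected to \emph{grow} like $\Omega^{1/2}$.

Our method resembles the differentiation by parts which Babin, Ilyin and Titi
\cite{BIT} developed for the Korteweg--de Vries equation. One writes
a term as a time derivative divided by a large frequency, uses the
equation again, and treats separately the resonances at which the
division fails. Our argument has three steps. First, we apply a similar
device to the energy itself, in physical space. Only the time
frequencies $\pm\Omega$ turn out to be resonant. The result is a
Poincar\'e inequality, and in convex domains also an $L^4$ Sobolev
inequality, whose constants tend to zero as $\Omega\to\infty$.
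Second, in an ellipsoid we differentiate by parts again, one inertial
mode at a time, and show that the linear solution is small in the norm
dictated by the Sobolev inequality. Third, we apply the contraction
principle in a Wiener algebra with respect to time, so that resonant
triads never have to be identified.

Section~\ref{S:Toy} explains the mechanism on a scalar model.
Section~\ref{S:Trans} contains the basic identities, and
section~\ref{S:Gen} treats general containers. The linear problem in
an ellipsoid is studied in section~\ref{S:Lin} and the nonlinear one
in section~\ref{S:Ell}. Four technical estimates are proved in
section~\ref{S:App}.

The literature on rotating fluids is large, and we mention only the
closest work. Global regularity under fast rotation is known in
periodic boxes \cite{BMN97}, \cite{BMN99}, \cite{G}, in the whole
space \cite{CDGG}, and in cylinders under slip-type boundary
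conditions \cite{MN}. The Ekman layers of weak solutions were
justified, for vanishing vertical viscosity, between parallel plates
\cite{GM}, \cite{Mas} and in a cylinder \cite{BDG}. The formal theory
of a contained rotating fluid is due to Greenspan \cite{Gr}, and our
boundary layer is a regularized form of his. The polynomial modes of
section~\ref{S:Lin} go back to Poincar\'e and Bryan \cite{Bry}. For
their completeness see \cite{IJW}, \cite{BR}.

Two more ideas are borrowed. A large skew-adjoint term can accelerate
dissipation, as was shown in general, without a rate, in \cite{CKRZ}.
Our multiplier is a positive commutator in the sense of Mourre
\cite{Mou}. It expresses the observation of Moffatt \cite{Mof} that
inertial waves carry helicity along the axis in a fixed direction.

Two questions are not answered here. The threshold for $\Omega$ in
Theorem~\ref{T:ell} comes from a compactness argument and is not
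explicit. In a general container, where inertial waves may focus on
attractors (cf.\ \cite{CS}), we do not exclude singularities during
the initial interval.

\section{Fast transport between two walls --- a model for the
mechanism}\label{S:Toy}

Consider $\partial_tu+\Omega\partial_xu=\partial_x^2u$ for $0<x<1$.
Under periodic boundary conditions the energy does not depend on
$\Omega$. Under Dirichlet conditions $\Omega$ is still absent from the
energy identity, but multiplication by $xu$ gives
\[
\int_0^1u^2dx=\frac1\Omega\,\frac d{dt}\int_0^1xu^2dx
+\frac2\Omega\int_0^1x(\partial_xu)^2dx .
\]
Thus, up to the dissipation, the energy is a time derivative divided
by the large parameter. It follows that
$\int_0^\infty\|u\|_{L^2}^2dt\le\Omega^{-1}\|u(0)\|_{L^2}^2$.

The vorticity equation for \eqref{NS} contains the term
$\Omega\partial_3u$, which suggests multiplying it by $x_3u$. Two new
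difficulties arise. The viscous term has one derivative too many, so
the multiplier must be smoothed. The time derivative falls on
$\curl u$ instead of $u$, and this produces a resonance.

\section{Transformations of the rotating Navier--Stokes equations}
\label{S:Trans}

Let $D$ be a bounded Lipschitz domain and let $\Omega\ge2$. We write
$\|\cdot\|_q$ for the norm in $L^q$, $\|\cdot\|=\|\cdot\|_2$ and
$\la u,w\ra=\int u\cdot\bar w$. Let $\cV$ be the space of solenoidal
fields in $C_c^\infty(D)$, and let $H$ and $V$ be its closures in $L^2$
and $H^1$. Fields are extended by zero outside $D$, and $V$ is normed
by $\|\nabla u\|$. The spaces are complexified whenever we use the
transform $\hat u(\tau)=\int e^{-i\tau t}u\,dt$. We denote by $\PP$
the orthogonal projection onto $H$ and by $A$ the Stokes operator, and
we set
\[
Ju=e_3\times u,\qquad \cC=\PP J,\qquad
R(\tau)=(i\tau+A+\Omega\cC)^{-1},\quad\tau\in\R .
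\]
Since $\cC$ is skew-adjoint on $H$, the operator $R(\tau):V'\to V$
exists and has norm at most one. For $g\in H$ the energy identity and
Plancherel's theorem give
\begin{equation}\label{en}
\|\nabla R(\tau)g\|^2\le\|g\|\,\|R(\tau)g\|,\qquad
\int_\R\|\nabla R(\tau)g\|^2d\tau=\pi\|g\|^2 .
\end{equation}

\begin{definition}
A \emph{weak solution} of \eqref{NS} is a weakly continuous function
$u:[0,\infty)\to H$ of class $L^2_{\rm loc}([0,\infty);V)$ which
satisfies \eqref{NS} against test fields from $\cV$ and obeys
\begin{equation}\label{ei}
\|u(t)\|^2+2\int_s^t\|\nabla u\|^2\le\|u(s)\|^2+2\int_s^t\la f,u\ra,
\qquad t\ge s,
\end{equation}
for $s=0$ and for almost every $s>0$. Such times $s$ are called
\emph{good}. The solution is \emph{strong} on an interval if it
belongs to $C(I;V)\cap L^2(I;D(A))$ for each compact subinterval $I$.
\end{definition}

\begin{remark}\label{R:classical}
The following classical facts \cite{CF}, \cite{So} are not affected by
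the bounded skew-adjoint term $\Omega\cC$. Weak solutions exist for
all $u^0\in H$. Data in $V$ generate a strong solution, which persists
while $\|\nabla u\|$ stays bounded. A weak solution which agrees with
a strong one at a good time agrees with it afterwards. In a smooth
domain a weak solution of class $L^8(0,T;L^4)$ with $u^0\in V$ is
strong on $[0,T]$. The theory of strong solutions uses the inequality
\begin{equation}\label{agmon}
\|u\|_\infty\le C\|\nabla u\|^{1/2}\|Au\|^{1/2},\qquad u\in D(A),
\end{equation}
which for Lipschitz domains is due to Brown and Shen \cite{BS}.
\end{remark}

\subsection{First differentiation by parts}

We work at a fixed time frequency $\tau=\omega\Omega$, where
$\partial_t+\Omega J$ becomes $\Omega(i\omega+J)$. Let
$e_\pm=(1,\pm i,0)/\sqrt2$, so that $Je_\pm=\mp ie_\pm$, and write
\[
u=u_+e_++u^\perp,\qquad u^\perp=u_-e_-+u_3e_3 .
\]

\begin{lemma}
For $u\in V$ and a real Lipschitz function $\phi=\phi(x_3)$,
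\begin{equation}\label{vir}
2\re\la(i\omega+J)u,\curl(\phi u)\ra=
\int\phi'\bigl((1-\omega)|u_+|^2+(1+\omega)|u_-|^2+|u_3|^2\bigr).
\end{equation}
The real bilinear form $Q(u,w)=\im\la(i\omega+J)u,w\ra$ is symmetric,
and
\begin{equation}\label{Q}
Q(u,u)=(\omega-1)\|u_+\|^2+(\omega+1)\|u_-\|^2+\omega\|u_3\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\curl(i\omega+J)u=i\omega\curl u-\partial_3u$ and
$-2\re\la\partial_3u,\phi u\ra=\int\phi'|u|^2$. Since
$\curl(\phi u)=\phi\curl u+\phi'Ju$, integration by parts gives
\[
2i\im\la\curl u,\phi u\ra=\la u,\phi'Ju\ra
=i\int\phi'(|u_+|^2-|u_-|^2).
\]
This proves \eqref{vir}. The statements about $Q$ follow from
$Je_\pm=\mp ie_\pm$.
\end{proof}

The left-hand sides will be estimated by means of the equation. For
$0<\delta\le1$ we introduce a Hilbert norm on $\cV$ and its dual norm,
\[
[\psi]_\delta^2=\|\psi\|^2+\delta^2\|\nabla\psi\|^2
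+\delta^4\|\nabla^2\psi\|^2,\qquad
|g|_\delta=\sup_{\psi\in\cV,\ [\psi]_\delta\le1}|\la g,\psi\ra| .
\]
The dual norm ignores gradients. By the H\"older and Sobolev
inequalities,
\begin{equation}\label{dual}
\begin{gathered}
|g|_\delta\le\min(\|g\|,\delta^{-1}\|g\|_{V'}),\\
|\dv(a\otimes w)|_\delta+|\dv(w\otimes a)|_\delta
\le C\delta^{-3/2}\|a\|\,\|\nabla w\|,\qquad w\in V,
\end{gathered}
\end{equation}
because $\|\nabla\psi\|_3\le C\delta^{-3/2}[\psi]_\delta$. For
$u\in V$ we set
\[
K_\omega=\frac{i\omega+J}{\max(1,|\omega|)},\qquad
N=\|\nabla u\|+\delta^{-1}|K_\omega u|_\delta,\qquad
\gamma=\gamma(\omega)=\min\bigl(1,\bigl|1-|\omega|\bigr|\bigr).
\]
In this section the constants depend only on $D$. Complex conjugation
reduces the case $\omega<0$ to the case $\omega>0$.

\begin{proposition}\label{P:key}
Let $u\in V$ and $\omega\ge0$. Then
\begin{align}
|\la(i\omega+J)u,\curl a\ra|&\le C\delta N\|\nabla a\|
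&&\text{if }\omega\le2,\ a\in H_0^1(D),\label{curl}\\
\gamma\|u\|&\le C\delta N&&\text{if }\omega\ge1,\label{ell}\\
\gamma\|u\|^2+\|u^\perp\|^2&\le C\delta N^2 .\label{nonres}
\end{align}
\end{proposition}

\begin{proof}
Let $S_\delta$ be the smoothing operator of Lemma~\ref{L:S}. The field
$\curl S_\delta a$ lies in $\cV$, and
$[\curl S_\delta a]_\delta\le C\|\nabla a\|$. In the pairing with
$\curl(a-S_\delta a)$ we move the curl to the first factor and get the
bound $C\|\nabla u\|\,\delta\|\nabla a\|$. This proves \eqref{curl}.
For $\omega\le1$ the estimate \eqref{nonres} follows from \eqref{curl}
and \eqref{vir} with $\phi=x_3$. For $\omega\ge1$ we use \eqref{Q}:
\[
c(\gamma\|u\|^2+\|u^\perp\|^2)\le
|K_\omega u|_\delta[S_\delta u]_\delta+2\|u\|\,\|u-S_\delta u\|
\le C\delta N(\|u\|+\delta N).
\]
This gives \eqref{ell} and, by Poincar\'e's inequality,
\eqref{nonres}.
\end{proof}

\subsection{Resonances}

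At $\omega=1$ the component $u_+$ drops out of both \eqref{vir} and
\eqref{Q}. We recover it from incompressibility.

\begin{proposition}
For all $u\in V$ and $\omega\in\R$,
\begin{equation}\label{res}
\|u\|^2\le C\delta^{1/2}N^2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\omega\ge0$ and $\partial_\pm=e_\pm\cdot\nabla$. Convolving $u_+$
in each horizontal plane with the locally integrable fundamental
solution of the Cauchy--Riemann operator $\partial_-$, we find $g$ with
$\partial_-g=u_+$ and $\|\nabla g\|_{L^2(D)}\le C\|\nabla u\|$. Since
$\la u,\nabla g\ra=0$, we obtain
\[
\|u_+\|^2=-\la u^\perp,\nabla g\ra\le C\|u^\perp\|\,\|\nabla u\| .
\]
It remains to use \eqref{nonres}.
\end{proof}

\subsection{Consequences for the evolution}

If $u=R(\tau)g$, $\omega=\tau/\Omega$ and
$\delta=\max(\Omega,|\tau|)^{-1/2}$, then
$K_\omega u=\delta^2(g+\Delta u)$ up to a gradient. Hence
\begin{equation}\label{NR}
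N\le2\|\nabla u\|+\min(\delta\|g\|,\|g\|_{V'}).
\end{equation}

\begin{corollary}\label{C:res}
We have
\begin{equation}\label{resolv}
\|R(\tau)\|_{H\to H}\le
\frac C{\Omega^{1/4}+\gamma(\tau/\Omega)\,\Omega^{1/2}} .
\end{equation}
If $g\in L^2(\R;H)$ and $\hat v=R\hat g$, then
\begin{gather}
|\tau|\,\|\hat v\|+\|A\hat v\|\le C\|\hat g\|
\qquad\text{for }|\tau|\ge2\Omega,\label{high}\\
\int_{|\tau|\le2\Omega}\|\nabla\hat v\|\,d\tau+\sup_t\|\nabla v(t)\|
\le C\Omega^{1/4}(\log\Omega)^{1/2}\|g\|_{L^2(\R;H)} .\label{low}
\end{gather}
\end{corollary}

\begin{proof}
By \eqref{en} and \eqref{NR},
$N^2\le C(\|g\|\|u\|+\delta^2\|g\|^2)$. Now \eqref{nonres} and
\eqref{res} give \eqref{resolv}. The imaginary part of the energy
identity gives $(|\tau|-\Omega)\|\hat v\|\le\|\hat g\|$, and
\eqref{high} follows from the equation. Next,
$\|\nabla\hat v\|\le\|R\|^{1/2}\|\hat g\|$ and
$\int_{|\tau|\le2\Omega}\|R\|\,d\tau\le C\Omega^{1/2}\log\Omega$. This
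bounds the integral in \eqref{low}. The part $v'$ of $v$ with
frequencies $|\tau|>2\Omega$ satisfies
$\|\nabla v'(t)\|^2\le2\int\|\partial_tv'\|\|Av'\|\le C\int\|g\|^2$ by
\eqref{high}.
\end{proof}

For $|\tau|/\Omega$ away from $1$, the estimate \eqref{resolv} gives
the damping rate $\Omega^{1/2}$ predicted by Ekman theory \cite{Gr},
for a container of any shape.

\begin{corollary}\label{C:poinc}
Let $\Omega^{-1/2}\le\delta\le1$. Let $u\in L^\infty(I;H)\cap L^2(I;V)$
satisfy $\partial_tu+\Omega Ju-\Delta u=g$ against $\cV$ on a bounded
interval $I$. Then
\begin{equation}\label{poinc}
\int_I\|u\|^2\le C\delta^{1/2}\Bigl(\sup_I\|u\|^2+
\int_I\|\nabla u\|^2+(\delta\Omega)^{-2}\int_I|g|_\delta^2\Bigr).
\end{equation}
\end{corollary}

\begin{proof}
Let $\chi(t)=\min(1,\delta^{-1}\operatorname{dist}(t,\R\setminus I))$.
Then
\[
(\partial_t+\Omega J)(\chi u)=\chi\Delta u+\chi g+\chi'u .
\]
We apply \eqref{res} to $\widehat{\chi u}(\tau)$ and integrate in
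$\tau$, using Plancherel's theorem in the Hilbert norm
$|\cdot|_\delta$. Here
$(\delta\Omega)^{-1}|\Delta u|_\delta\le\|\nabla u\|$ and
$(\delta\Omega)^{-2}\int\chi'^2\le2$. The part of $I$ where $\chi<1$
contributes at most $2\delta\sup\|u\|^2$.
\end{proof}

\section{{\it A priori} estimates and regularity in an arbitrary
container}\label{S:Gen}

\begin{theorem}\label{T:gen}
Let $D$ be a bounded Lipschitz domain and let $F>0$. There are positive
constants $\Omega_0$, $C$, $c$, depending only on $D$ and $F$, such
that the following holds if $\Omega\ge\Omega_0$ and
$\|f\|_{L^\infty(0,\infty;L^2)}\le F$. Every weak solution of
\eqref{NS} is strong and satisfies $\|u\|\le C\Omega^{-1/4}$ on
$[t_*,\infty)$, where
\[
t_*=C\bigl(\Omega^{-1/4}+(\|u^0\|/\Omega)^{1/5}\bigr).
\]
If $u^0=0$, this is true with $t_*=0$. If $u$ and $\tilde u$ are weak
solutions with the same force and $s$ exceeds both their times $t_*$,
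then
\begin{equation}\label{sync}
\|u(t)-\tilde u(t)\|\le
Ce^{-c\Omega^{1/4}(t-s)}\|u(s)-\tilde u(s)\|,\qquad t\ge s .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Decay of the energy.} Let $k,L\ge1$ satisfy $k^{4/5}\ge2FL$.
Suppose that $\|u(s)\|\le\varrho$ at a good time $s$, where
$\varrho\ge k\Omega^{-1/4}$. Put
\[
\delta=\min\bigl(1,(\varrho/\Omega)^{2/5}\bigr)\ge\Omega^{-1/2},
\qquad I=[s,s+L\delta^{1/2}].
\]
Then $2F|I|\le\varrho$, so \eqref{ei} gives $\sup_I\|u\|\le2\varrho$
and $\int_I\|\nabla u\|^2\le2\varrho^2$. If $\delta<1$, then
$g=f-\dv(u\otimes u)$ satisfies
$(\delta\Omega)^{-1}|g|_\delta\le\delta F+C\|\nabla u\|$ by
\eqref{dual}. Hence \eqref{poinc} yields
\[
\int_I\|u\|^2\le C_0\delta^{1/2}\varrho^2,\qquad C_0=C_0(D)\ge1 .
\]
If $\delta=1$, this is Poincar\'e's inequality. We fix $L=8C_0$ and
then $k$. The second half of $I$ now contains a good time at which
$\|u\|\le\varrho/2$. We repeat the argument, halving $\varrho$ until it
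equals $k\Omega^{-1/4}$ and keeping it fixed afterwards. Summing the
lengths of the intervals, we find a good time
$t_1\le C(\Omega^{-1/4}+(\|u^0\|/\Omega)^{1/5})$ such that
\begin{equation}\label{small}
\|u(t)\|\le2k\Omega^{-1/4},\qquad
\int_t^{t+\Omega^{-1/4}}\|\nabla u\|^2\le C\Omega^{-1/2},
\qquad t\ge t_1 .
\end{equation}
If $u^0=0$, then $t_1=0$. From here on the constants may depend on $F$.

\emph{Comparison with the linear solution.} Let $v$ solve \eqref{NS}
without the nonlinear term and with $v(0)=0$. The preceding argument
shows that $v$ satisfies \eqref{small} for all $t\ge0$. For
$\alpha=\Omega^{1/4}$ the function $e^{\alpha t}v$ solves the linear
problem with the force $e^{\alpha t}(f+\alpha v)$, whose norm is at
most $Ce^{\alpha t}$. We cut this force off after time $t$ and apply
\eqref{low}. This gives
\begin{equation}\label{gradv}
\|\nabla v(t)\|^2\le C\Omega^{1/4}\log\Omega .
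\end{equation}
Recall that $\|v\|_4^4\le C\|v\|\|\nabla v\|^3$. On an interval
$I=[s,s+L'\Omega^{-1/4}]$ with $L'\ge1$ we therefore have
\[
\int_I\|\nabla v\|^4\le CL'\Omega^{-1/4}\log\Omega,\qquad
\int_I\|v\|_4^4\le CL'\Omega^{-5/8}(\log\Omega)^{1/2}.
\]
Let $w=u-v$ and let $s\ge t_1$ be good. As in the proof of weak--strong
uniqueness, $v$ may be used as a test function, and \eqref{ei} implies
\[
\|w(t)\|^2+2\int_s^t\|\nabla w\|^2\le\|w(s)\|^2
+2\int_s^t|\la(w+v)\cdot\nabla w,v\ra| .
\]
The last integrand is at most
$\frac12\|\nabla w\|^2+C\|\nabla v\|^4\|w\|^2+\|v\|_4^4$. If $\Omega$
is large in terms of $L'$, it follows that
\begin{equation}\label{w1}
\sup_I\|w\|^2+\int_I\|\nabla w\|^2\le4(\|w(s)\|^2+\beta),
\qquad\beta=\Omega^{-3/5}.
\end{equation}
We apply \eqref{poinc} to $w$ with $\delta=\Omega^{-1/2}$ and
$g=-\dv(w\otimes u+v\otimes w+v\otimes v)$. By \eqref{dual} and
\eqref{small},
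$(\delta\Omega)^{-1}|g|_\delta\le C\|\nabla w\|+\|v\|_4^2$. Hence
\[
\int_I\|w\|^2\le C_1\Omega^{-1/4}(\|w(s)\|^2+\beta),
\]
where $C_1\ge1$ is independent of $L'$. We fix $L'=8C_1$. Then the
second half of $I$ contains a good time $s'$ with
$\|w(s')\|^2\le\frac14(\|w(s)\|^2+\beta)$. By iteration and \eqref{w1},
\begin{equation}\label{w2}
\|w(t)\|^2\le C\bigl(e^{-c\Omega^{1/4}(t-s)}\|w(s)\|^2+\beta\bigr),
\qquad t\ge s .
\end{equation}
Let $\varepsilon>0$ and let $\Omega$ be large in terms of
$\varepsilon$. We conclude that $\|w(t)\|^2\le\varepsilon\Omega^{-1/2}$
for $t\ge t_2=t_1+C_\varepsilon\Omega^{-1/4}$. If $u^0=0$, we can take
$t_2=0$.

\emph{Regularity.} By \eqref{w1}, every interval of length $1/\Omega$
to the right of $t_2$ contains a good time $s$ with
$\|\nabla w(s)\|^2\le C\varepsilon\Omega^{1/2}$. If $u^0=0$, then $s=0$
is such a time. The solution is strong just after $s$, and while it
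remains so, \eqref{agmon} gives
\[
\frac d{dt}\|\nabla w\|^2\le
C\bigl(\Omega^2\|w\|^2+\|\nabla u\|^6+\|\nabla u\|^3\|Av\|\bigr).
\]
From $\frac d{dt}\|\nabla v\|^2+\|Av\|^2\le2\Omega^2\|v\|^2+2F^2$ and
\eqref{gradv} we get $\int_s^{s+3/\Omega}\|Av\|\le C\Omega^{-1/4}$. Let
$0<\eta\le1$. As long as $t\le s+3/\Omega$ and
\begin{equation}\label{boot}
\|\nabla u\|^2\le\eta\,\Omega^{1/2},
\end{equation}
these bounds imply
$\|\nabla u\|^2\le C(\varepsilon+\eta^{3/2})\Omega^{1/2}$. We choose
first $\eta$ and then $\varepsilon$ so small that the right-hand side
is at most $\frac12\eta\Omega^{1/2}$. By continuity $u$ is strong and
satisfies \eqref{boot} on $[s,s+3/\Omega]$. These intervals overlap and
cover $[t_2+1/\Omega,\infty)$. If $u^0=0$, they cover $[0,\infty)$.

\emph{Difference of two solutions.} By \eqref{small} and \eqref{boot},
$\int_I\|\nabla\tilde u\|^4\le C\eta$. If $\eta$ was chosen small
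enough, the proofs of \eqref{w1} and \eqref{w2} apply to $w=u-\tilde u$
with $g=-\dv(w\otimes u+\tilde u\otimes w)$ and $\beta=0$. This gives
\eqref{sync}.
\end{proof}

\section{The linear problem in an ellipsoid}\label{S:Lin}

From now on $D=\{x:|G^{-1}x|<1\}$, where $G$ is an invertible matrix.
Let $\Gamma=\partial D$, let $\nu$ be the outer normal, and let
$\|\cdot\|_\Gamma$ be the norm in $L^2(\Gamma)$. Since $D$ is convex,
Lemma~\ref{L:L4} and \eqref{NR} give, for
$\delta=\max(\Omega,|\tau|)^{-1/2}$,
\begin{equation}\label{R4}
\|R(\tau)g\|_4\le C\delta^{1/4}\|g\|_{V'},\qquad
\|R(\tau)g\|_4\le C\delta^{1/4}(\|\nabla R(\tau)g\|+\delta\|g\|).
\end{equation}
The first bound gains a factor $\Omega^{-1/8}$ in the nonlinear term.
Accordingly, the aim of this section is the following statement.

\begin{proposition}\label{P:lin}
For $g\in H$ let
\[
I_\Omega(g)=\Omega^{-1/8}\int_\R\min(1,\Omega/|\tau|)\,
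\|R(\tau)g\|_4\,d\tau .
\]
If $u^0\in H\cap C^\infty(\bar D)$, then
$I_\Omega(u^0)+I_\Omega(\cC u^0)\to0$ as $\Omega\to\infty$.
\end{proposition}

\subsection{Inertial modes}

Let $\mathcal P_n$ be the space of polynomials of degree at most $n$.
Let $H_n$ be the orthogonal complement of $H\cap\mathcal P_{n-1}^3$ in
$H\cap\mathcal P_n^3$. We put $E_\omega=\ker(i\omega+\cC)$. Each
$\Theta\in E_\omega$ has a \emph{pressure} $p\in H^1(D)$, defined up to
a constant by $(i\omega+J)\Theta=\nabla p$. A nonzero polynomial
element of $E_\omega$ is called a \emph{mode} of frequency $\omega$.
The next lemma is classical \cite{Bry}, \cite{IJW}, \cite{BR}. We
include its short proof.

\begin{lemma}\label{L:modes}
{\rm(i)} $H=\bigoplus H_n$, each $H_n$ is invariant under $\cC$, and
all frequencies lie in $(-1,1)$.

{\rm(ii)} Every $u^0\in H\cap C^\infty(\bar D)$ is a sum of modes
$\Phi_j$ with $\sum\|\Phi_j\|_{C^m}<\infty$ for all $m$.

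{\rm(iii)} If $p$ is the pressure of a mode in $H_n$, then on the unit
sphere $p\circ G$ is a constant plus a spherical harmonic of degree
$n+1$.
\end{lemma}

\begin{proof}
(i) Let $Z\in\mathcal P_n^3$ be orthogonal to
$\nabla\mathcal P_{n+1}$, and let $q=|G^{-1}x|^2$. Testing with the
gradients of $(1-q)\dv Z$ and of $Z\cdot\nabla q$, we find $\dv Z=0$
and then $Z\cdot\nu=0$. Thus $\PP$ preserves $\mathcal P_n^3$, which
gives the first two claims. Clearly $|\omega|\le1$. If $\Phi\in E_1$,
then $\Phi^\perp=0$ by \eqref{Q}. The zero extension of $\Phi_+$ is
then holomorphic in horizontal planes, so it vanishes. The case
$\omega=-1$ follows by conjugation.

(ii) The distance from $u^0$ to $\mathcal P_n^3$ decays faster than any
power of $n$ by Jackson's theorem. Hence so does its component in
$H_n$. The dimension of $H_n$ grows polynomially in $n$. By Markov's
inequality, so does the ratio of the $C^m$ and $L^2$ norms on $H_n$.

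(iii) Let $\Phi\in H_n$ be the mode, so that $p\in\mathcal P_{n+1}$.
Let $Y$ be a homogeneous harmonic polynomial of degree $l$, where
$1\le l\le n$. The field $Z(x)=G(\nabla Y)(G^{-1}x)$ is solenoidal and
lies in $\mathcal P_{n-1}^3$. Therefore
\[
l\,|\det G|\int_{S^2}(p\circ G)\bar Y=\la\nabla p,Z\ra
=-\la\Phi,\PP(i\omega+J)Z\ra=0 . \qedhere
\]
\end{proof}

For a constant skew-Hermitian matrix $K$ we shall use the form
\begin{equation}\label{B}
\cB(a,\psi)=\delta\la\nabla a,\nabla\psi\ra+\delta^{-1}\la Ka,\psi\ra .
\end{equation}
We denote by $K_\Gamma$ the compression of $K$ to the complexified
tangent plane of $\Gamma$. The integer $m$ is henceforth that of
Lemma~\ref{L:layer}.

\subsection{Second differentiation by parts}

We now divide by the difference between $\tau$ and the frequency of a
mode.

\begin{lemma}\label{L:far}
There is $\alpha>0$ with the following property. For every mode $\Phi$
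of frequency $\omega$ and every $L\ge1$, the contribution of
$|\tau-\omega\Omega|\ge L\Omega^{1/2}$ to $I_\Omega(\Phi)$ is at most
$C(L^{-\alpha}+\Omega^{-\alpha/2})\|\Phi\|_{C^m}$. Moreover,
$I_\Omega(\Phi)\le C\|\Phi\|_{C^m}$. Here $C$ depends only on $D$.
\end{lemma}

\begin{proof}
Let $\|\Phi\|_{C^m}=1$, $\sigma=\tau-\omega\Omega$,
$\delta=\max(\Omega,|\tau|)^{-1/2}$ and $K=K_{\tau/\Omega}$. On $V$,
the form $\cB$ is that of the operator $\delta R(\tau)^{-1}$. Take
$b_1$ and $Z$ from Lemma~\ref{L:layer} with $U=\Phi|_\Gamma$ and
$0<\kappa\le1$. Then $\Phi+b_1\in V$, and for $\psi\in V$
\[
\cB(\Phi+b_1,\psi)=\la i\delta\sigma\Phi+KZ+\ell,\psi\ra,\qquad
\|\ell\|_{V'}\le C(\kappa^{1/4}\delta^{1/2}+\kappa^{-m}\delta).
\]
In other words,
\[
i\sigma R(\tau)\Phi=\Phi+b_1-\delta^{-1}R(\tau)(\PP KZ+\ell).
\]
Let $h(\tau)$ be the norm of $\nabla R(\tau)\PP:H^2(D)\to L^2(D)$. The
embedding $H^2\subset L^2$ is Hilbert--Schmidt in dimension three.
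Summing \eqref{en} over an orthonormal basis of $H^2$, we get
$\int h^2d\tau\le C$. By \eqref{R4},
\[
|\sigma|\,\|R(\tau)\Phi\|_4\le
C\bigl(\kappa^{-m}(1+\delta^{-3/4}h(\tau))
+\kappa^{1/4}\delta^{-1/4}\bigr).
\]
Consider a shell $\rho\le|\sigma|<2\rho$ with $\rho\ge\Omega^{1/2}$. On
it $\delta^{-2}$ is comparable to $\Lambda=\max(\Omega,\rho)$. Put
$\xi=\rho\Lambda^{-1/2}$, so that $1\le\xi\le\Lambda^{1/2}$. By the
Cauchy--Schwarz inequality, the integral of $\|R(\tau)\Phi\|_4$ over
the shell is at most
\[
C\Lambda^{1/8}\bigl(\kappa^{-m}(\Lambda^{-1/8}+\xi^{-1/2})
+\kappa^{1/4}\bigr)\le
C\Lambda^{1/8}(\kappa^{-m}\xi^{-1/4}+\kappa^{1/4}).
\]
We choose $\kappa=\xi^{-1/(4m+1)}$ and $\alpha=1/(16m+4)$. The shell
then contributes at most $C(\Omega/\Lambda)^{7/8}\xi^{-\alpha}$ to
$I_\Omega(\Phi)$. Summation over $\rho=2^jL\Omega^{1/2}$, $j\ge0$,
proves the first claim. By \eqref{R4} and \eqref{en}, the interval
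$|\sigma|\le\Omega^{1/2}$ contributes at most
$C\Omega^{-1/4}(\Omega^{1/4}+1)$. This proves the second claim.
\end{proof}

\subsection{The resonant band}

The space $E_\omega$ may have infinite dimension. We measure its
elements by their friction at the wall. With $K=i\omega+J$ we set
\[
\tr\Theta=\bigl\||K_\Gamma|^{-3/4}\nabla_\Gamma p\bigr\|_\Gamma ,
\qquad\Theta\in E_\omega ,
\]
and $\tr\Theta=\infty$ if the tangential gradient $\nabla_\Gamma p$ is
not in $L^2(\Gamma)$. A mode satisfies
$\nabla_\Gamma p=K_\Gamma\Theta$, so for a mode
$\tr\Theta=\||K_\Gamma|^{1/4}\Theta\|_\Gamma$. If $Z$ is smooth and
solenoidal and $Z\cdot\nu=-\dv_\Gamma W$, then
\begin{equation}\label{pump}
\la KZ,\Theta\ra=-\la Z,\nabla p\ra
=-\int_\Gamma W\cdot\nabla_\Gamma\bar p ,
\end{equation}
where the last integral is a pairing with a distribution.

\begin{lemma}\label{L:near}
Let $\Phi$ be a mode of frequency $\omega$ and let
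$u=\Omega^{1/2}R(\omega\Omega+\zeta\Omega^{1/2})\Phi$. As
$\Omega\to\infty$, the quantity $\Omega^{-1/8}\|u\|_4$ stays bounded
locally uniformly in $\zeta\in\R$, and it tends to zero for each
$\zeta$.
\end{lemma}

\begin{proof}
We use \eqref{B} with $\delta=\Omega^{-1/2}$ and $K=i\omega+J$. Then
\begin{equation}\label{ueq}
\cB(u,\psi)=\la\Phi-i\zeta u,\psi\ra,\qquad\psi\in V .
\end{equation}
Since $|\omega|<1$, the estimates \eqref{resolv} and \eqref{en} give
$\|u\|+\delta^{1/2}\|\nabla u\|\le C$. The boundedness follows from
\eqref{R4}. Now fix $\zeta$ and consider any sequence $\Omega\to\infty$
along which $\delta^{1/4}\|u\|_4\to\lambda$ and $u\to\Theta_*$ weakly
in $H$. We must show that $\lambda=0$. Multiplying \eqref{ueq} by
$\delta$, we see that $\Theta_*\in E_\omega$. Let $p_*$ be its
pressure.

We first prove that $\tr{\Theta_*}<\infty$. Apply Lemma~\ref{L:layer}
to the matrix $-K$, a fixed $\kappa$, and $U=MW$, where $W$ is an
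arbitrary smooth tangent field. The field $\psi=b_1-b_2$ belongs to $V$
and tends to zero in $L^2$, so $\cB(u,\psi)\to0$ by \eqref{ueq}.
Replacing $K$ by $-K$ turns $\cB$ into its adjoint. Hence \eqref{lay2}
and \eqref{pump} give in the limit
\[
\Bigl|\int_\Gamma W\cdot\nabla_\Gamma\bar p_*\Bigr|
\le C(\varepsilon_1+\varepsilon_2)\le C\||M|^{3/2}W\|_\Gamma,
\qquad|M|^4=\kappa^2+|K_\Gamma|^2 .
\]
Here $C$ does not depend on $\kappa$. Thus
$\||M|^{-3/2}\nabla_\Gamma p_*\|_\Gamma\le C$, and we let $\kappa\to0$.

Next, let $\Theta\in E_\omega$ be any polynomial field. Take $b_1$, $Z$
and $M$ from Lemma~\ref{L:layer} for the matrix $K$, a fixed $\kappa$,
and $U=\Theta|_\Gamma$. The field $w=u-\Theta-b_1\in V$ converges
weakly in $H$ to $\Theta_*-\Theta$, and
\begin{equation}\label{weq}
\cB(w,\psi)=\la\Phi-i\zeta u-KZ-\ell,\psi\ra,\qquad
\limsup\delta^{-1/2}\|\ell\|_{V'}\le C_\Theta\kappa^{1/4}.
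\end{equation}
We put $\psi=w$ and take the real part, noting that
$\re\la i\zeta u,w\ra=\re\la i\zeta(\Theta+b_1),w\ra$. With
\eqref{pump} this gives
\begin{multline*}
\limsup\delta\|\nabla w\|^2\le
2\|\Phi-i\zeta\Theta\|\,\|\Theta_*-\Theta\|\\
+2\||M|^{1/2}\Theta\|_\Gamma\,\tr{\Theta_*-\Theta}
+C_\Theta^2\kappa^{1/2}.
\end{multline*}
Equation \eqref{weq} also shows that
$\delta^{-1}|Kw|_\delta\le\|\nabla w\|+\delta^{-1}\|\ell\|_{V'}+O(1)$.
Since $\Theta+b_1$ stays bounded, Lemma~\ref{L:L4} applied to $w$
yields
\[
\lambda^2\le C\bigl(\limsup\delta\|\nabla w\|^2
+C_\Theta^2\kappa^{1/2}\bigr),\qquad C=C(D).
\]
Letting $\kappa\to0$, we arrive at
\[
\lambda^2\le C\bigl(\|\Phi-i\zeta\Theta\|\,\|\Theta_*-\Theta\|
+\tr\Theta\,\tr{\Theta_*-\Theta}\bigr).
\]
By Lemma~\ref{L:dense} the right-hand side can be made arbitrarily
small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:lin}]
Let $\Phi$ be a mode. By Lemma~\ref{L:near} and dominated convergence
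in $\zeta$, the contribution of
$|\tau-\omega\Omega|\le L\Omega^{1/2}$ to $I_\Omega(\Phi)$ tends to
zero for each $L$. With Lemma~\ref{L:far} this gives
$I_\Omega(\Phi)\to0$. For $u^0=\sum\Phi_j$ as in Lemma~\ref{L:modes}
we have
\[
I_\Omega(u^0)+I_\Omega(\cC u^0)\le2\sum_jI_\Omega(\Phi_j).
\]
The terms of the series are dominated by $C\|\Phi_j\|_{C^m}$, so its
sum tends to zero.
\end{proof}

\section{Global regularity in an ellipsoid}\label{S:Ell}

\begin{theorem}\label{T:ell}
Let $D$ be an ellipsoid, $u^0\in V\cap C^\infty(\bar D)$ and $F>0$.
There is $\Omega_1=\Omega_1(D,u^0,F)$ such that, for all
$\Omega\ge\Omega_1$ and all $f$ with
$\|f\|_{L^\infty(0,\infty;L^2)}\le F$, the problem \eqref{NS} has
exactly one weak solution, and this solution is strong on $[0,\infty)$.
\end{theorem}

\begin{proof}
Let $T=\Omega^{-1/6}$. For large $\Omega$ we have $t_*<T$ in
Theorem~\ref{T:gen}. By Remark~\ref{R:classical} it therefore suffices
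to construct a solution of class $C([0,T];L^4)\cap L^2(0,T;V)$. Such a
solution satisfies the energy identity automatically.

Let $Y$ be the Banach space of real continuous functions
$z:\R\to H\cap L^4$ which vanish for $t\le0$ and have finite norm
\[
\|z\|_Y=\int_\R\|\hat z(\tau)\|_4\,d\tau .
\]
Let $X$ be a tensor field with $\hat X\in L^1(\R;L^2)$ which vanishes
for $t\le0$. We define $\mathcal SX$ by
$\widehat{\mathcal SX}=-R\dv\hat X$. This is a bounded continuous
$V$-valued solution of the linear problem with the force $-\dv X$. It
vanishes for $t\le0$, because unforced solutions decay exponentially.
By \eqref{R4} and Young's inequality,
\begin{equation}\label{bil}
\|\mathcal S(z\otimes\tilde z)\|_Y\le
C\Omega^{-1/8}\|z\|_Y\|\tilde z\|_Y .
\end{equation}
Only one of the two factors needs to vanish for $t\le0$.

We put $a=e^{-|t|}u^0$ and seek $u=a+z$, where
\begin{equation}\label{fix}
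z=z_0+z_1+\mathcal S(a\otimes z+z\otimes a+z\otimes z),
\end{equation}
\[
\hat z_0=R(\tau)u^0-\frac{u^0}{1+i\tau},\qquad \hat z_1=R\hat g,
\qquad g=\mathbf 1_{[0,T]}\PP(f-a\cdot\nabla a).
\]
Both $z_0$ and $z_1$ vanish for $t\le0$. For $|\tau|\ge\Omega$ we write
\[
\hat z_0=(1+i\tau)^{-1}R(\tau)(u^0-Au^0-\Omega\cC u^0)
\]
and note that $\|R(\tau)(u^0-Au^0)\|_4\le C|\tau|^{-1/8}$ by
\eqref{R4}. Hence Proposition~\ref{P:lin} gives
\[
\|z_0\|_Y\le\Omega^{1/8}\bigl(I_\Omega(u^0)+I_\Omega(\cC u^0)\bigr)
+C\log\Omega=o(\Omega^{1/8}).
\]
For $|\tau|\ge2\Omega$ we have
$\|\hat z_1\|_4\le C|\tau|^{-5/8}\|\hat g\|$ by \eqref{high}. For
$|\tau|\le2\Omega$ we use \eqref{R4} and \eqref{low}. Together these
give
\[
\|z_1\|_Y\le C\Omega^{1/8}(\log\Omega)^{1/2}T^{1/2}=o(\Omega^{1/8}),
\]
uniformly in $f$. Finally, $\|a\|_Y\le C$. In view of \eqref{bil}, the
right-hand side of \eqref{fix} is a contraction of the ball
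$\|z\|_Y\le c\,\Omega^{1/8}$ if $c$ is small and $\Omega$ is large. Its
fixed point gives the required solution on $[0,T]$.
\end{proof}

\begin{remark}
If $D$ is a ball or a spheroid with axis $e_3$, it is also a fixed
domain in the laboratory frame. Theorem~\ref{T:ell} then concerns the
ordinary Navier--Stokes equations with the boundary velocity
$\frac\Omega2e_3\times x$ and the initial velocity
$u^0+\frac\Omega2e_3\times x$.
\end{remark}

\section{Appendix. Interior and boundary estimates}\label{S:App}

The first lemma is a standard construction, cf.\ \cite{EG}.

\begin{lemma}\label{L:S}
Let $D$ be a bounded Lipschitz domain and $0<\delta\le1$. There is a
linear map $S_\delta:H_0^1(D)^3\to C_c^\infty(D)^3$ which takes $V$
into $\cV$ and satisfies
\[
\|a-S_\delta a\|\le C\delta\|\nabla a\|,\qquad
\|\nabla^jS_\delta a\|\le C\delta^{1-j}\|\nabla a\|,\quad j=1,2,3 .
\]
\end{lemma}

\begin{proof}
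We glue the outward directions of the Lipschitz charts by a partition
of unity. This gives a field $X\in C_c^\infty(\R^3)^3$ and numbers
$c,\epsilon_0>0$ with the following property. For
$0<\epsilon\le\epsilon_0$ the map $\Xi(x)=x+\epsilon X(x)$ is a
diffeomorphism which sends the $2c\epsilon$-neighborhood of
$\R^3\setminus D$ into $\R^3\setminus D$. The Piola transform
$a'=\det(\nabla\Xi)(\nabla\Xi)^{-1}a\circ\Xi$ vanishes on this
neighborhood, and it is solenoidal if $a$ is. It satisfies
$\|a'-a\|\le C\epsilon\|\nabla a\|$ and
$\|\nabla a'\|\le C\|\nabla a\|$. We take $\epsilon=\epsilon_0\delta$
and mollify $a'$ at the scale $c\epsilon$.
\end{proof}

\begin{lemma}\label{L:L4}
Let $D$ be bounded and convex. Then for all $u\in V$, $\omega\in\R$ and
$0<\delta\le1$
\[
\|u\|_4\le C\delta^{1/4}N,\qquad
N=\|\nabla u\|+\delta^{-1}|K_\omega u|_\delta .
\]
\end{lemma}

\begin{proof}
For $\omega\ge2$ this follows from \eqref{ell} and
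$\|u\|_4^4\le C\|u\|\|\nabla u\|^3$. So let $0\le\omega\le2$ and put
$h=\min(1,\delta/\gamma)$. We write $\|g(z)\|$ for the $L^2$ norm of
$g$ on the plane $x_3=z$.

\emph{Scales above $h$.} We claim that for all $z$
\begin{equation}\label{slab}
h^{-1}\int_{|x_3-z|<h}|u^\perp|^2\le C\delta N^2 .
\end{equation}
If $h=1$, this is \eqref{nonres}. Let $h=\delta/\gamma$ and
$S^2=h^{-1}\int_{|x_3-z|<h}|u|^2$. We use \eqref{vir} with
$\phi'=h^{-1}\mathbf 1_{|x_3-z|<h}$ and $|\phi|\le1$. By \eqref{curl}
its left-hand side is at most
\[
C\delta N(N+h^{-1/2}S)=C\delta N^2+C\delta^{1/2}N\gamma^{1/2}S .
\]
If $\omega\le1$, the right-hand side of \eqref{vir} dominates
$\gamma S^2$. If $\omega\ge1$, then
$\gamma S^2\le4\gamma\|u\|\|\nabla u\|$ and \eqref{ell} applies. In
both cases $\gamma S^2\le C\delta N^2$, and \eqref{slab} follows from
\eqref{vir}.

\emph{Scales below $h$.} We claim that
\begin{equation}\label{shift}
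\|u^\perp(\cdot+y)-u^\perp\|^2\le C|y|\delta N^2,\qquad|y|\le h .
\end{equation}
If $\omega\le1/2$, then $h\le2\delta$ and this is clear. Let
$\omega\ge1/2$, $x_0\in D$ and $0\le s\le h$. By convexity the field
$u^s(x)=e^{2s}u(x_0+e^s(x-x_0))$ lies in $V$. Moreover,
$\partial_su^s=\curl(u^s\times(x-x_0))$. Hence $u^s-u=\curl a$ with
$a\in H_0^1$ and $\|\nabla a\|\le Cs\|\nabla u\|$, and \eqref{curl}
gives $|Q(u,u^s-u)|\le Cs\delta N^2$. Also $Q(u^s,u^s)=e^sQ(u,u)$, and
$|Q(u,u)|\le C\delta N^2$ by \eqref{nonres}. The symmetry of $Q$
implies
\[
Q(u^s-u,u^s-u)=(e^s-1)Q(u,u)-2Q(u,u^s-u)\le Cs\delta N^2 .
\]
Since $\gamma\|u^s-u\|^2\le C\gamma s^2N^2\le Cs\delta N^2$, the
formula \eqref{Q} yields $\|(u^s-u)^\perp\|^2\le Cs\delta N^2$. We
subtract the fields $u^s$ for two centers $x_0,x_1\in D$ and undo the
dilation. This gives the bound $Cs\delta N^2$ for the shift
$y=(e^s-1)(x_0-x_1)$. Such shifts fill a ball of radius $cs$, and
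\eqref{shift} follows by the triangle inequality.

\emph{Interpolation.} Let $\varphi_r$ be a standard mollifier on $\R^3$
at the scale $r$, and let $g=\nabla\varphi_r*u^\perp$. We have
\[
\|g(z)\|^2\le Cr^{-2}\delta N^2\qquad\text{for all }r>0\text{ and }z .
\]
For $r\ge h$ this follows from \eqref{slab}. For $r\le h$ it follows
from \eqref{shift} and $\|g(z)\|^2\le2\|g\|\|\partial_3g\|$, because
the derivatives of $\varphi_r$ have mean zero. Incompressibility reads
$\partial_+u_+=-\partial_-u_--\partial_3u_3$, and $\partial_+$ is
elliptic in the plane. So the same bound holds for the horizontal
gradient of the whole field $\varphi_r*u$.

Let $u=\sum u_\mu$ be the Littlewood--Paley decomposition in
$(x_1,x_2)$, with $\mu\in2^{\mathbb Z}$. Let $g_\mu$ be the
Hardy--Littlewood maximal function of $z\mapsto\|\nabla u_\mu(z)\|$.
Writing $u_\mu=(u_\mu-\varphi_r*u_\mu)+\varphi_r*u_\mu$, we find
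\[
\|u_\mu(z)\|\le Crg_\mu(z)+C(\mu r)^{-1}\delta^{1/2}N .
\]
The best choice of $r$ gives
$\mu^2\|u_\mu(z)\|^4\le C\delta N^2g_\mu(z)^2$. By the embedding
$\dot B^{1/2}_{2,4}(\R^2)\subset L^4(\R^2)$ and the maximal theorem,
\[
\|u\|_4^4\le C\sum_\mu\int\mu^2\|u_\mu(z)\|^4dz
\le C\delta N^2\|\nabla u\|^2 . \qedhere
\]
\end{proof}

The Ekman layer breaks down on the curves where $K_\Gamma$ is singular,
the so-called critical latitudes. The parameter $\kappa$ below removes
this singularity.

\begin{lemma}\label{L:layer}
Let $\Gamma$ be smooth and $0<\kappa,\delta\le1$. Let $K$ be a
skew-Hermitian matrix of norm at most $2$, and put
$M=(\kappa+K_\Gamma)^{1/2}$. For each smooth tangent field $U$ on
$\Gamma$ there are smooth solenoidal fields $b_1$, $b_2$, $Z$ in
$\bar D$, with $Z$ independent of $\delta$, such that $b_j=-U$ and
$Z\cdot\nu=-\dv_\Gamma(M^{-1}U)$ on $\Gamma$, and
\begin{gather}
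\|b_j\|_\infty+\delta^{-1/2}\|b_j\|+\|Z\|_{H^2}\le CB,\qquad
B=\kappa^{-m}\|U\|_{C^m},\label{lay1}\\
|\cB(b_j,\psi)-j^{-1}\la KZ,\psi\ra|\le
C(\varepsilon_j+\delta B)\,\delta^{1/2}\|\nabla\psi\|,\qquad\psi\in V.
\label{lay2}
\end{gather}
Here $\varepsilon_1=\kappa^{1/4}\|U\|_\Gamma\le
\varepsilon_2=\||M|^{1/2}U\|_\Gamma$, the integer $m$ is absolute, and
$C$ depends only on $D$.
\end{lemma}

\begin{proof}
The matrix $M$ is normal. Its eigenvalues $\mu$ satisfy
$|\mu|\ge\kappa^{1/2}$ and $\re\mu\ge|\mu|/\sqrt2$. By the Cauchy
integral formula $M^{\pm1}$ are smooth on $\Gamma$, with derivatives
bounded by powers of $1/\kappa$. Let $d$ be the distance to $\Gamma$.
We extend $M$, $U$ and $\nu$ along the normals to a collar, so that
$\nu=-\nabla d$. Let $\chi(d)$ be a cutoff to the collar, equal to one
near $\Gamma$. We set
\[
b_j=\frac\delta j\curl\bigl(\chi\,\nu\times(e^{-jMd/\delta}-1)M^{-1}U
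\bigr),\qquad Z=-\curl(\chi\,\nu\times M^{-1}U).
\]
These fields are solenoidal and have the stated boundary values.

We call $r(x,d/\delta)$ a \emph{profile} if $r(x,s)$ is supported in
the collar and is $O(Be^{-\kappa^{1/2}s/2})$, together with the
finitely many derivatives that are used. The integer $m$ may increase
from line to line. Then
\[
b_j=b_j^0+\delta\,(\text{profile})+\delta Z/j,\qquad
b_j^0=-\chi e^{-jMd/\delta}U,
\]
which gives \eqref{lay1}. The normal part of $\delta^{-1}Kb_j^0$ has
the form $\delta^{-1}r(x,d/\delta)\nu$. It differs by a profile from
the gradient of $\int_{d/\delta}^\infty r(x,s)\,ds$. Hence, up to a
gradient,
\[
-\delta\Delta b_j+\delta^{-1}Kb_j=\frac{KZ-\delta^2\Delta Z}j
-\delta^{-1}\bigl(\kappa+(j^2-1)M^2\bigr)b_j^0+(\text{profile}).
\]
By Hardy's inequality $|\la g,\psi\ra|\le C\|dg\|\|\nabla\psi\|$. For a
profile and for $\delta^2\Delta Z$ we have
$\|dg\|\le CB\delta^{3/2}$. For the middle term we diagonalize $M$ and
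integrate along the normals. This gives
\[
\|dg\|\le C\delta^{1/2}
\bigl\||M|^{-3/2}(\kappa+(j^2-1)M^2)U\bigr\|_\Gamma
\le C\delta^{1/2}\varepsilon_j . \qedhere
\]
\end{proof}

\begin{lemma}\label{L:dense}
Let $D$ be an ellipsoid and $|\omega|<1$. The polynomial elements of
$E_\omega$ are dense in the Hilbert space
$\{\Theta\in E_\omega:\tr\Theta<\infty\}$ with the norm
$(\|\Theta\|^2+\tr\Theta^2)^{1/2}$.
\end{lemma}

\begin{proof}
On tangent vectors $K_\Gamma=i\omega+\nu_3\,\nu\times{}$. Its
eigenvalues are $is_\pm$, where $s_\pm=\omega\pm\nu_3$. The
corresponding eigenprojections $\pi_\pm$ of $\nu\times{}$ are smooth.
Since the Gauss map is a diffeomorphism, each of $s_\pm$ vanishes
simply on a smooth closed curve. With $q=\nabla_\Gamma p$ we have
\[
\tr\Theta^2=\sum_\pm\int_\Gamma|s_\pm|^{-3/2}|\pi_\pm q|^2 .
\]
We regard $q$ as a one-form and identify $\Gamma$ with the unit sphere
by means of $G$. Until the end of the proof, $\nabla$ is the connection
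of the round metric and $\mathcal L=\nabla^*\nabla$.

Let $\Theta=\sum\Theta_n$ with $\Theta_n\in H_n\cap E_\omega$, and
correspondingly $q=\sum q_n$. By Lemma~\ref{L:modes}(iii),
$\mathcal Lq_n=\lambda_nq_n$ with $\lambda_n=(n+1)(n+2)-1$. So the
series for $q$ converges in $L^2$. Since $q_n=K_\Gamma\Theta_n$, the
form $\pi_\pm q_n$ vanishes where $s_\pm=0$. For small $t>0$ consider
\[
\Theta^t=\sum(1+t\lambda_n)^{-1}\Theta_n,\qquad
y=(1+t\mathcal L)^{-1}q=\sum(1+t\lambda_n)^{-1}q_n .
\]
The last series converges in $H^1(\Gamma)$. Hence $\pi_\pm y$ vanishes
where $s_\pm=0$, and by Hardy's inequality $\Theta^t$ lies in the
closure of the polynomial elements. Also $\Theta^t\to\Theta$ in $H$ as
$t\to0$. A closed subspace is weakly closed, so it remains to bound
$\tr{\Theta^t}$ uniformly in $t$.

Fix a sign and omit it from the notation. We have
$\|y\|_\Gamma+t^{1/2}\|\nabla y\|_\Gamma\le C\|q\|_\Gamma$. Therefore
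$z=\pi y$ satisfies
\[
z+t\mathcal Lz=\pi q+r,\qquad\|r\|_\Gamma\le Ct^{1/2}\|q\|_\Gamma .
\]
The weight $\varpi=(s^2+Lt)^{-3/4}$ obeys
$|\nabla\varpi|\le C(Lt)^{-1/2}\varpi$. We fix $L$ large and multiply
the equation by $\varpi\bar z$. This gives
\[
\int\varpi(|z|^2+t|\nabla z|^2)\le C\int\varpi|\pi q+r|^2
\le C\bigl(\tr\Theta^2+t^{1/4}\|q\|_\Gamma^2\bigr).
\]
Where $|s|\ge t^{1/2}$ we have $|s|^{-3/2}\le C\varpi$. In the
remaining strip Hardy's inequality gives
\[
\int_{|s|<t^{1/2}}|s|^{-3/2}|z|^2\le
Ct^{1/4}\int_{|s|<t^{1/2}}|\nabla z|^2\le C\int\varpi\,t|\nabla z|^2 .
\]
Thus $\tr{\Theta^t}\le C\tr\Theta$.
\end{proof}

\end{document}
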